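\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}
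\newcommand{\ii}{\mathrm{i}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tev}{\widetilde{ev}}
\newcommand{\sslash}{\mathord{/\mkern-6mu/}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{The Abelian-Nonabelian Correspondence for Orbifolds in All Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected complex reductive group $G$ with maximal torus $T$ act on a smooth projective variety $Z$, and suppose that $Z\sslash G$ and $Z\sslash T$ are Deligne-Mumford stacks. We express the Gromov-Witten classes of $Z\sslash G$, in every genus and with arbitrary insertions from Chen-Ruan cohomology, in terms of those of $Z\sslash T$. The stabilizers may be nonabelian, and neither positivity nor semisimplicity is assumed. As an application, the Gromov-Witten theory of every projective orbifold is computed from that of an orbifold with abelian stabilizers.
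\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let a connected complex reductive group $G$, with maximal torus $T$ and Weyl group $W$, act on a polarized variety $Z$. The \emph{abelian-nonabelian correspondence} of \cite{BCK,CKS} predicts the genus-zero Gromov-Witten invariants of $Z\sslash G$ from those of $Z\sslash T$. For affine l.c.i.\ varieties and free actions, Webb \cite{W1} proved its counterpart for small quasimap $I$-functions: one passes from $T$ to $G$ by inserting a hypergeometric factor for each root. A small $I$-function is a single point on the Lagrangian cone of the genus-zero theory. Here we prove a correspondence for the whole Gromov-Witten theory, in all genera, for projective quotients with arbitrary finite stabilizers.

\subsection{Statement of the main result}\label{sec:statement}
Let $Z$ be a smooth projective $G$-variety with an ample linearization $L$. (For affine or singular $Z$, see Corollary \ref{cor:affine}.) Our only hypothesis is that $Z^{ss}(T)=Z^s(T)$. The Hilbert-Mumford criterion then gives $Z^{ss}(G)=Z^s(G)$, so
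\[
X=[Z^s(G)/G]\qquad\text{and}\qquad Y=[Z^s(T)/T]
\]
are smooth proper Deligne-Mumford stacks. Write $H_X$ and $H_Y$ for their Chen-Ruan cohomology. Thus $H_Y=\bigoplus_{t\in T}H^*(Y_t)$ with $Y_t=[Z^s(T)^t/T]$. The statement needs three ingredients.

The first is a choice of Novikov weights and a matching action of $W$. Coefficients lie in an algebraically closed field $\Bbbk\supset\CC$. Fix a homomorphism $\chi:H_2^G(Z,\QQ)\to\Bbbk^\times$; one may take $\chi=1$, while a generic $\chi$ records curve classes. Let $\varrho$ be half the sum of the positive roots. If $\tilde\beta\in H^T_2(Z,\QQ)$ maps to $\beta\in H_2^G(Z,\QQ)$, put
\[
q^\beta=\chi(\beta)q^{\beta(L)},\qquad q^{\tilde\beta}=e^{2\pi\ii\tilde\beta(\varrho)}q^\beta .
\]
We let $w\in W$ act on $a\in H^*(Y_t)$ by $\hat wa=(\varrho-w^{-1}\varrho)(t)\,w_*a$. Denote by $H_Y^+$ and $H_Y^-$ the invariant and anti-invariant subspaces.

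The second is a comparison of state spaces. Identify each root $\rho$ with the first Chern class of its line bundle, and define $\omega=(\omega_t)_t$ by
\begin{equation}\label{eq:omega}
\omega_t=|W|^{-1/2}\prod_{\rho>0}\bigl(-\ii\, e^{\pi\ii\age_t(-\rho)}\bigr)\prod_{\rho>0,\ \rho(t)=1}\rho .
\end{equation}
Lifting a class from $X$ to $Y$ and multiplying it by $\omega$ gives an isometry $\varpi:H_X\to H_Y^-$ (Lemma \ref{lem:varpi}).

The third is a decomposition of cohomological field theories (CohFTs). A CohFT on $V$, taken up to translation, defines what we call a \emph{theory} on $V[[z]]$. Isomorphisms of theories are given by Givental's $R$-matrix action. We prove in Section \ref{sec:blocks} that over an algebraically closed field every theory is canonically a direct sum of \emph{blocks}, one for each local factor of its Frobenius algebra.

Let $\Omega^X_u$ be the CohFT of ancestor Gromov-Witten classes of $X$ at $u\in H_X$, let $S^X_u$ be the fundamental solution of the quantum connection, and similarly for $Y$.

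\begin{theorem}\label{thm:main}
Let $\sigma$ be the general even element of $H_Y^+$, and define $\varphi(\sigma)\in H_X[[q,\sigma]]$ by $S^Y_\sigma(\varpi 1)=\varpi\bigl(1+\varphi(\sigma)/z+O(z^{-2})\bigr)$.
\begin{enumerate}
\item The fundamental solutions satisfy
\begin{equation}\label{eq:main}
S^Y_\sigma\circ\varpi=\varpi\circ S^X_{\varphi(\sigma)}.
\end{equation}
\item Over an algebraic closure of $\Frac\Bbbk[[q,\sigma]]$, the map
\[
\Psi=|W|^{-1/2}\,\varpi^{-1}\circ\sum_{w\in W}\sgn(w)\,\hat w
\]
induces a bijection from the free $W$-orbits of blocks of $\Omega^Y_\sigma$ to the blocks of $\Omega^X_{\varphi(\sigma)}$. It maps each block in a free orbit to the corresponding block of $\Omega^X_{\varphi(\sigma)}$ by an isomorphism of theories.
\end{enumerate}
\end{theorem}

To compute $\Omega^X_{\varphi(\sigma)}$, one therefore selects a block of $Y$ from each free orbit, applies $\Psi$ to their sum, and translates so that the unit is $1$. Setting $\sigma=0$ and undoing the shift by $\varphi(0)\in qH_X[[q]]$ then yields all Gromov-Witten classes of $X$ in $H^*(\Mb_{g,n})$.

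Differentiating \eqref{eq:main} gives $\varpi(d\varphi(\xi)\star b)=\xi\star\varpi(b)$. For free actions this is the relation conjectured in \cite{CKS} and proved there for flag varieties. Coates, Lutz and Shafi \cite{CLS} reformulated the conjecture, deduced it from \cite{W1} for free quotients of vector spaces, and asked for an analogue in higher genus. Flag bundles are studied in \cite{CLS,CK}. For orbifolds, a genus-zero conjecture appears in \cite{OP}. The closest results are Webb's formula for small $I$-functions when the relevant centralizers are connected \cite{W2} (see also \cite{SW}), and the formula of Gonz\'alez and Woodward for solutions of the quantum differential equation in the untwisted sector \cite{GW1}. All of these concern genus zero.

We do not treat disconnected groups. Nor do we treat the non-proper quotients that the $I$-function formula of \cite{W1} allows.

\subsection{Extensions and applications}
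The theorem applies to any affine $G$-variety whose abelian quotient is a smooth proper Deligne-Mumford stack, with no l.c.i.\ hypothesis (Corollary \ref{cor:affine}). Moreover, every projective orbifold occurs as $X$ (Corollary \ref{cor:all}).

\subsection{Conventions and notation}
For a character $\xi$ and an element $t\in T$ of finite order, $\age_t(\xi)\in[0,1)$ is defined by $\xi(t)=e^{2\pi\ii\age_t(\xi)}$. Odd classes have odd coordinates. The ideal generated by $q$ and the formal coordinates in use is $\fm$. Replacing $L$ by a power, we assume that it is very ample and that its invariant sections embed the coarse spaces of $X$ and $Y$ in projective spaces. Empty quotients are allowed, and disconnected $Z$ are treated one component at a time.

We follow \cite{AGV} for orbifold Gromov-Witten theory, with $\psi$ classes taken on the coarse curve. At a marking of order $r$, the map $\tev_*$ is $r$ times pushforward to the rigidified inertia stack, followed by inversion of the band. If the marked gerbe is trivialized, this is pushforward to the inertia stack followed by inversion. We set
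\begin{align*}
\Omega_{u,g,n}(a_1,\dots,a_n)&=\sum_{\beta,m}\frac{q^\beta}{m!}\,st_*\Bigl(\prod_{i\le n}ev_i^*a_i\prod_{i>n}ev_i^*u\cap[\Mb_{g,n+m}(X,\beta)]^\vir\Bigr),\\
S_u(a)&=a+\sum_{\beta,m}\frac{q^\beta}{m!}\,\tev_{1*}\Bigl(\frac{ev_2^*a\prod_{i>2}ev_i^*u}{z-\psi_1}\cap[\Mb_{0,2+m}(X,\beta)]^\vir\Bigr),
\end{align*}
where $st$ maps to $\Mb_{g,n}$, and $J(u)=S_u(1)$. Recall that $z\partial_\xi S_u=S_u\circ(\xi\star)$ and that $S_u$ preserves the pairing $(a(-z),b(z))$. A series $f\equiv1\bmod\fm$ \emph{lies on the cone} if $f=S_u(p)$, where $u\equiv0$, $p\equiv1\bmod\fm$, and $p$ has no negative powers of $z$; see \cite{Giv2}. The pair $(u,p)$ is then unique.

\subsection{Organization of the paper}
Section \ref{sec:classical} constructs $\varpi$. Section \ref{sec:I} extends Webb's formula to an $I$-function with bubbles and insertions, and Section \ref{sec:zero} deduces part (1) of the theorem. Section \ref{sec:blocks} constructs blocks. Section \ref{sec:higher} proves part (2) by induction on $\dim G$: after multiplying $Z$ by the Lie algebra of $G$, each block of $X$ becomes Galois conjugate to a block of a quotient by a proper Levi subgroup. Section \ref{sec:apps} contains the applications.

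\section{The correspondence for Chen-Ruan cohomology}\label{sec:classical}
\subsection{The twisted Weyl action}
The operators $\hat w$ define an action of $W$ by isometries. If a twisted curve in $Y$ has class $\tilde\beta$ and markings in the sectors $t_i$, then $e^{2\pi\ii\tilde\beta(\xi)}=\prod_i\xi(t_i)$ for each character $\xi$. Hence $q^{w\tilde\beta}\prod_i(\varrho-w^{-1}\varrho)(t_i)=q^{\tilde\beta}$. It follows that $\hat w$ carries $\Omega^Y_u$ and $S^Y_u$ to $\Omega^Y_{\hat wu}$ and $S^Y_{\hat wu}$.

\subsection{The isometry $\varpi$}
Let $\HH=\bigoplus_tH_T^*(Z^t)$, summed over the $t$ with $Y_t\ne\emptyset$. Let $C_t$ be the centralizer of $t$ in $G$, and let $W_t\supset W_t^0$ be the Weyl groups of $C_t$ and of its identity component $C^0_t$. The inertia stack of $X$ is the union of the stacks $[Z^s(G)^t/C_t]$ over $t$ modulo $W$, and $Z^s(G)^t$ is the semistable locus of $C^0_t$ in $Z^t$. The invariants of the untwisted action are $\HH^W=\bigoplus_{t\bmod W}H^*_{C_t}(Z^t)$. By \cite{Kir}, restriction gives surjections
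\[
\kappa_T:\HH\to H_Y,\qquad\kappa_G:\HH^W\to H_X .
\]

\begin{lemma}\label{lem:varpi}
The anti-invariant part of $\HH$ for the action $\hat w$ is $\omega\HH^W$. The rule $\varpi(\kappa_Ga)=\kappa_T(\omega a)$ defines a bijective isometry $H_X\to H_Y^-$.
\end{lemma}
\begin{proof}
The reflection $s$ in a simple root $\alpha$ permutes the other positive roots. Treating the cases $\alpha(t)=1$ and $\alpha(t)\neq1$ separately, we get $\omega_{st}=-\alpha(t)s_*\omega_t$. So $\omega$ is anti-invariant. If $a$ is anti-invariant, then $a_t$ is anti-invariant under $W_t^0$ in the usual sense. Since $H_T^*(Z^t)=H^*_T(pt)\otimes_{H^*_{C^0_t}(pt)}H^*_{C_t^0}(Z^t)$ is free over $H^*_T(pt)$, the class $a_t$ is uniquely divisible by $\omega_t$. The quotient $a/\omega$ lies in $\HH^W$.

We have $\omega_t\omega_{t^{-1}}=|W|^{-1}\prod_{\rho(t)=1}\rho$. Apply Martin's integration formula \cite{Mar} to $C_t^0$, and use $C_t/C_t^0=W_t/W_t^0$. For $a\in H^*_{C_t}(Z^t)$ this gives
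\[
\int_{[Z^s(G)^t/C_t]}a=\frac1{|W_t|}\int_{Y_t}a\prod_{\rho(t)=1}\rho .
\]
Therefore $(\kappa_T(\omega a),\kappa_T(\omega b))=(\kappa_Ga,\kappa_Gb)$ for $a,b\in\HH^W$. The pairings on $H_X$ and $H_Y^-$ are nondegenerate, so the surjections from $\HH^W$ to these two spaces have the same kernel.
\end{proof}

\section{The gauged $I$-function}\label{sec:I}
The constructions below are written for $G$. They apply equally to $T$, with the weights $q^{\tilde\beta}$. Embed the coarse space of $X$ in $\PP^N$ by invariant sections $s_0,\dots,s_N$ of $L$, and let $h$ be the hyperplane class. Let $\tau$ be the general element of a finite-dimensional graded subspace of $H^*_G(Z)$, which we enlarge whenever necessary.

\subsection{Gauged maps}
We use a variant of the gauged maps of \cite{Woo}.
\begin{definition}
A \emph{gauged map} consists of
\begin{itemize}
\item a genus-zero twisted curve $C$ with one gerbe marking $\infty$, and a principal $G$-bundle $\sP$ on $C$ such that $C\to BG$ is representable;
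\item a contraction $p:\hat C\to C$ of trees of rational curves, called bubbles, and distinct smooth points $y_1,\dots,y_n\in\hat C$;
\item a $C$-morphism $f:\hat C\to\sP\times_GZ$ such that each component contracted by $f$ has at least three special points.
\end{itemize}
Its \emph{base points} are the images in $C$ of the bubbles, the $y_i$, and the points where $f$ is unstable. They must be finite in number and distinct from $\infty$ and the nodes. A gauged map of class $\beta$ has \emph{degree} $d=\beta(L)+n$.
\end{definition}

Let $\fL_d$ be the stack of gauged maps of degree $d$. A bundle on $\hat C$ descends to $C$ exactly when it is trivial on the bubbles, and this condition is open. So $\fL_d$ is open in the stack of maps $\hat C\to[Z/G]$, over the smooth stack of data $(\hat C\to C,y_i)$. It has the usual relative perfect obstruction theory, dual to $R\Gamma(\hat C,f^*\mathbb T_{[Z/G]})$. We weight its virtual class by
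\[
\bw=\frac{q^\beta}{n!}\prod_iev_{y_i}^*\tau ,
\]
which is homogeneous of degree $d$ in $q$ and the coordinates of $\tau$.

Let $\fQ_d$ be the smooth algebraic stack of one-pointed genus-zero prestable quasimaps to $\PP^N$ of degree $d$.

\begin{lemma}\label{lem:proper}
There is a proper morphism $\fL_d\to\fQ_d$ of Deligne-Mumford type. It preserves base loci and is given by $[s_0:\dots:s_N]$ away from them.
\end{lemma}
\begin{proof}
We use Givental's contraction; see \cite{PR}. Since $L$ has nonnegative degree on the components of the bubbles, $p_*f^*L$ is flat and commutes with base change. Its canonical map to $\det p_*f^*L$ is an isomorphism away from the bubbles and vanishes under the nonconstant ones. Thus the sections of $L$ define a quasimap $C\to[\hat Z/G\times\CC^*]$, where $\hat Z$ is the affine cone. Adding the divisors $p(y_i)$ gives a prestable quasimap to
\[
X=(\hat Z\times\AA^n)\sslash\bigl(G\times\CC^*\times(\CC^*)^n\bigr)
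\]
of degree one in each of the last $n$ factors. Let $\fL'_d$ be the stack of such quasimaps of total degree $d$. Multiplying the $s_i$ by the coordinates of $\AA^n$ defines a morphism $\fL'_d\to\fQ_d$.

Properness of this morphism is smooth-local on $\fQ_d$, so we may add ordinary markings that make the curve stable. It then becomes a base change of a morphism between stacks of $0^+$-stable quasimaps of fixed degree. These are proper and Deligne-Mumford by \cite[Thm~2.7, Sec~2.4]{CCK}.

A point of $\fL_d$ over a given point of $\fL'_d$ is a twisted stable map of bounded degree to $\sP\times_GZ$, together with a (necessarily unique) identification of its contraction with the given quasimap. So $\fL_d\to\fL_d'$ is separated, of finite type and of Deligne-Mumford type. For the valuative criterion, take the limit as a twisted stable map \cite{AV}. Away from the base locus of the given family, the limit is the section defined by that family, so it is a gauged map. Its contraction agrees with the given family outside finitely many regular points of the total space, and hence everywhere.
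\end{proof}

\subsection{The $I$-function}
Let $\CC^*$ act on $\PP^1$ with tangent weight $z$ at $0$. Let $B_d$ be the variety of quasimaps $\PP^1\to\PP^N$ of degree $d$ with no base point at $\infty$. It is smooth over $\fQ_d$, and it is a vector bundle over its fixed locus $\PP^N$, with Euler class $e_d=\prod_{j=1}^d(h+jz)^{N+1}$. The \emph{graph space} $QG_d=B_d\times_{\fQ_d}\fL_d$ is Deligne-Mumford and has proper fixed locus. Evaluating at $\infty$, define
\[
I^X=1+\sum_{d\ge1}I_d,\qquad I_d=\tev_*\Bigl(\frac{\bw\cap[QG_d^{\CC^*}]^\vir}{e(N^\vir)}\Bigr).
\]

\subsection{Abelianization of the $I$-function}
Let $\PP_a$ be $\PP^1$ with an orbifold point of order $a$ at $\infty$. A rational cocharacter $\lambda$ of $T$ with denominator $a$ defines a $T$-bundle $\sT_\lambda$ on $\PP_a$ on which each character $\xi$ has degree $\lambda(\xi)$. A finite cover of $\CC^*$ acts on $\sT_\lambda$, trivially on the fiber at $\infty$; the weight of $\xi$ at $0$ is then $\lambda(\xi)z$. Put $t_\lambda=\exp(-2\pi\ii\lambda)$.

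Let $F_\lambda$ be the stack of $\CC^*$-fixed marked stable sections of $\sT_\lambda\times_TZ$ with all bubbles and markings over $0$. Such a section is constant away from $0$. Hence $F_\lambda$ is proper once the class and the number of markings are fixed. Evaluation at $\infty$ defines
\[
J_\lambda=ev_*\Bigl(\frac{\bw\cap[F_\lambda]^\vir}{e(N^\vir)}\Bigr),
\]
a series with coefficients in $H^*_T(Z^{t_\lambda})((z^{-1}))$. We place it in the sector $t_\lambda$. In this formula $\bw$ contains $q^\beta$, without the phase. For $m\in\QQ$ set
\[
A_m(\delta)=\frac{\prod_{k\le m,\ k-m\in\ZZ}(\delta+kz)}{\prod_{k\le0,\ k-m\in\ZZ}(\delta+kz)} .
\]
The next statement is the formula of \cite{W1,W2} in our setting. Its proof follows those papers; compare also \cite{GW1}.

\begin{proposition}\label{prop:abel}
For $\tau\in H^*_G(Z)$ we have
\[
I^X=\kappa_G\sum_\lambda\Bigl(\prod_\rho A_{\lambda(\rho)}(\rho)\Bigr)J_\lambda ,
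\]
where the sum over each $W$-orbit has coefficients in $\HH^W((z^{-1}))$. For $\tau\in H_T^*(Z)$ we have $I^Y=\kappa_T\sum_\lambda e^{2\pi\ii\lambda(\varrho)}J_\lambda$.
\end{proposition}
\begin{proof}
The second formula is the first one for the group $T$. After passing to a cover of $\CC^*$, a fixed family in $QG_d$ is an equivariant gauged map with $C=\PP_a$. Its base points lie at $0$. The action on the fiber of $\sP$ at $\infty$ fixes a stable point, so it is trivial. On each of the two charts of $\PP_a$, an equivariant bundle is pulled back from the origin. Hence $\sP$ is fiberwise induced from some $\sT_\lambda$, with $\lambda$ unique up to $W$.

The Euler class of the cohomology of the root line bundle $\rho$ on $\PP_a$, with $m=\lambda(\rho)$, is the ratio
\begin{equation}\label{eq:weights}
\prod_{k\le m,\ k-m\in\ZZ}(\rho+kz)\Big/\prod_{k<0,\ k-m\in\ZZ}(\rho+kz).
\end{equation}
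In particular $H^1(\ad\sP)$ has no fixed part, so $\sP$ is rigid as an equivariant bundle. Restriction to $\infty$ identifies its equivariant automorphism group with the parabolic subgroup $P_\lambda\subset C^0_{t_\lambda}$ whose roots satisfy $\lambda(\rho)\in\ZZ_{\ge0}$. The fixed locus is therefore the union over $\lambda$ modulo $W$ of the stacks $[ev^{-1}(Z^s(G))/P_\lambda]\subset[F_\lambda/P_\lambda]$.

The virtual tangent complex of $QG_d$ is an extension of $R\Gamma(\ad\sP)[1]$ by that of the stack of sections. The fixed part of $R\Gamma(\ad\sP)[1]$ is the tangent complex of $BP_\lambda$. So the virtual class of the fixed locus is induced by $[F_\lambda]^\vir$. By \eqref{eq:weights}, the moving part multiplies $J_\lambda$ by
\[
\prod_\rho A_{\lambda(\rho)}(\rho)\cdot\prod_{\lambda(\rho)\in\ZZ_{<0}}\rho .
\]
It remains to push forward along $[Z^t/P_\lambda]\to[Z^t/C_t]$, where $t=t_\lambda$. We localize on the fiber $C_t/P_\lambda$. Its $T$-fixed points correspond to the $\lambda'\in W\lambda$ with $t_{\lambda'}=t$. The tangent weights at $\lambda'$ are the roots with $\lambda'(\rho)\in\ZZ_{<0}$, and they cancel the second product.
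\end{proof}

\section{Relate the genus-zero theories}\label{sec:zero}
\subsection{A mirror theorem}
The next proposition is a version of the mirror theorems of Woodward \cite{Woo} and Zhou \cite{Zho}. We give a proof adapted to our definitions, based on Gathmann's recursion \cite{Gat}. Localization on an auxiliary space over $X$ is used for a similar purpose in \cite{Wan}.

\begin{proposition}\label{prop:mirror}
The series $I^X$ lies on the cone of $X$.
\end{proposition}
\begin{proof}
Regard $\PP^N$ as the hyperplane $\{y=0\}$ of $\PP^{N+1}$. Let a second copy of $\CC^*$ scale $y$, so that the normal bundle has class $h-\nu$. Let $\cK^\circ_d\subset\Mb_{0,1}(\PP^{N+1},d)$ be the locus of irreducible curves having contact of order exactly $d$ with $\PP^N$ at the marking, and let $\cK_d$ be its closure. We use two facts from \cite[Sec~1--3]{Gat}.

First, for a map in $\cK_d$ the preimage of $\PP^N$ is connected and contains the marking. By stability it contains every node. Forgetting $y$ therefore defines a $\CC^*$-invariant morphism $\cK_d\to\fQ_d$.

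Second, the $d$-th derivative of $y$ at the marking is an equivariant section of a line bundle of class $h-\nu+d\psi$. It vanishes exactly on $\cK_d\setminus\cK^\circ_d$, and its divisor is
\begin{equation}\label{eq:gathmann}
\sum\frac{d_1\cdots d_k}{k!}[D],\qquad D=\Mb_{0,1+k}(\PP^N,d_0)\times_{(\PP^N)^k}\prod_{i=1}^k\cK_{d_i}.
\end{equation}
The sum is over $k\ge0$ and $d_0+\dots+d_k=d$ with $d_1,\dots,d_k>0$.

Since $\fQ_d$ is smooth, a class $c$ on $\cK_d$ has a refined product with $[\fL_d]^\vir$ on the proper stack $\cK_d\times_{\fQ_d}\fL_d$. Working equivariantly, put
\[
\Lift(c)=\tev_*\bigl(\bw\cap(c\cdot[\fL_d]^\vir)\bigr),\qquad\theta_d=d\Lift[\cK_d],\qquad\theta=\sum_d\theta_d .
\]
Each $\theta_d$ is a \emph{polynomial} in $\nu$. We compute it by localization.

At the fixed points of $\cK_d\setminus\cK_d^\circ$ the class $\psi$ has weight zero, so $h-\nu+d\psi$ is invertible there. On the smooth stack $\cK_d^\circ$ this class vanishes. If $E_d$ is the fixed locus of $\cK^\circ_d$ and $z_d=(\nu-h)/d$, it follows that
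\begin{equation}\label{eq:Kd}
d[\cK_d]=\frac{d[E_d]}{e(N_{E_d})}-\sum\frac{d_1\cdots d_k}{k!}\,\frac{[D]}{z_d-\psi}.
\end{equation}

A gauged map over $D$ is a twisted stable map to $X$ of degree $d_0$ with $k$ gauged maps attached. The nodes are not base points, so the normalization sequence splits the virtual class as in \cite[Sec~5.3]{AGV}. The stack of twisted curves is ramified to order $r$ along the divisor of a node of order $r$, which supplies the factor $r$ in $\tev_*$. Hence $\Lift$ takes the sum in \eqref{eq:Kd} to $[zJ(\theta)]_d-\theta_d$. Here $[\ ]_d$ denotes the part of degree $d$ in $q$ and $\tau$.

Next, $[\cK_d^\circ/\CC^*]=[B_d/\mathrm{Aut}(\PP^1,\infty)]$, both being the locus of smooth curves in $\fQ_d$. This identifies $[E_d/\CC^*]$ with $\PP^N\times B\CC^*$ and $z$ with $z_d$. The normal bundle has Euler class $e_d/z$, and $E_d$ is a $\mu_d$-gerbe over $\PP^N$. Virtual localization \cite{GP} shows that $I_d$ is the lift of $[B_d]=[\PP^N]/e_d$. So $\Lift$ takes the first term on the right of \eqref{eq:Kd} to $zI_d|_{z=z_d}$. We conclude that $I_d$ and $[J(\theta)]_d$ agree at $z=z_d$. Equivalently,
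\[
I_d=[J(\theta)]_d\big|_{\nu=h+dz}.
\]

Let $f=J\bigl(sh+\sum_de^{sd}\theta_d(\nu)\bigr)$, a family on the cone with formal parameters $s$ and $\nu$. By the divisor equation, $f=\sum_de^{s(h+dz)/z}[J(\theta)]_d$. Thus $I^X$ is the value of $f_\epsilon=\exp(\epsilon z\partial_s\partial_\nu)f$ at $s=\nu=0$ and $\epsilon=1$. To write $f_\epsilon=S_u(p)$ it suffices to solve
\[
z\partial_\epsilon p+\partial_\epsilon u\star p=(z\partial_s+\partial_su\,\star)(z\partial_\nu+\partial_\nu u\,\star)p .
\]
This can be done order by order in $\epsilon$. Indeed, $p$ is invertible at $z=0$, so the constant term in $z$ determines $\partial_\epsilon u$, and the other terms determine $\partial_\epsilon p$. At $s=\nu=0$, the series $f_\epsilon$ is $1$ modulo $(q,\tau)$ and has coefficients polynomial in $\epsilon$. The same polynomiality holds for $u$ and $p$, which are recovered from $f_\epsilon$ by induction on the degree in $q$ and $\tau$. So we may set $\epsilon=1$.
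\end{proof}

\subsection{Derivatives of the $I$-function}
Write $\sF^Y_\tau(\gamma)=z\partial_\gamma I^Y$, and extend this linearly over $\Bbbk[z,q^{\pm1}]$. Define $\sF^X_\tau$ likewise. For $\gamma\in H^*_T(Z)$, these derivatives lie in the untwisted sector modulo $\fm$. Inverting $q$ makes every sector accessible.

\begin{proposition}\label{prop:onto}
For every $b\in H_Y$ there is $\gamma\in H^*_T(Z)[z,q^{\pm1}]$ with $\sF^Y_0(\gamma)=b+O(q)$.
\end{proposition}

For toric orbifolds, compare the quantum Kirwan surjectivity of \cite{GW2}. We use the shift operators of \cite{Iri1}, for rational cocharacters, and a support argument in the style of \cite{Iri2}. See \cite{Gon} for their relation to the quantum Kirwan map.

\begin{proof}
Let $\sh_\lambda$ be the substitution $\xi\mapsto\xi+\lambda(\xi)z$ in the equivariant parameters. For a component $\Sigma$ of $Z^T$, let $\beta(\lambda,\Sigma)$ be the class of the constant sections of $\sT_\lambda\times_TZ$ through $\Sigma$. It is linear in $\lambda$. Its $L$-degree is $\lambda(L_\Sigma)$, where $L_\Sigma$ is the weight of $L$ on $\Sigma$. On localized equivariant cohomology define
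\[
(\cS_\lambda f)|_\Sigma=q^{\beta(\lambda,\Sigma)}\frac{\sh_\lambda(f|_\Sigma)}{\prod_\delta A_{\lambda(\delta)}(\delta)},
\]
where $\delta$ runs over the equivariant Chern roots of $N_{\Sigma/Z}$. A $T$-fixed point of $F_\lambda$ is a constant section with fixed bubbles and markings over $0$. Localization gives
\begin{equation}\label{eq:shift}
J_\lambda=\cS_\lambda J^Z(\tau),
\end{equation}
where $J^Z$ is the $T$-equivariant $J$-function. With $M=S^Z_0$, we obtain $\sF_0^Y(\gamma)=\sum_\lambda e^{2\pi\ii\lambda(\varrho)}\kappa_T(\cS_\lambda M\gamma)$.

Fix a rational cocharacter $\mu$, put $t=t_\mu$, and let $c\in H^*_T(Z^t)$. We first find $\gamma$ with
\begin{equation}\label{eq:leading}
\cS_\mu M\gamma=c+(\text{positive powers of }q).
\end{equation}
Let a bar denote $z\mapsto-z$. The product $A_m(\delta)\overline{A_{-m}(\delta)}$ equals $(\delta+mz)/\delta$ for $m\in\ZZ$, and $\delta+mz$ otherwise. Together with unitarity of $M$, this gives
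\begin{equation}\label{eq:unitary}
(\cS_\mu M\gamma,\ \overline{\cS_{-\mu}M}\gamma')_{Z^t}=\sh_\mu(\gamma,\gamma')_Z .
\end{equation}
Form $\sT_{-\mu}\times_TZ$ over $\PP_r$, where $r\ge2$ is a multiple of the denominator of $\mu$. Consider its twisted stable sections with an ordinary marking and a marking of order $r$ mapping isomorphically to $\infty$. Insert the pushforward of $\gamma'$ from the fiber over $0$ at the first marking, and $c$ at the second. Sum the integrals with weights $q^\beta$, replace $z$ by $-z$, and call the result $\ell(\gamma')$.

These moduli stacks are proper, so the coefficients of $\ell(\gamma')$ are polynomials in the equivariant parameters and $z$. Also $\ell$ is $\sh_\mu$-semilinear. By Poincar\'e duality, $\ell(\gamma')=\sh_\mu(\gamma,\gamma')_Z$ for some $\gamma\in H^*_T(Z)[z]((q^{1/r}))$. On the other hand, localization gives $\ell(\gamma')=(c',\overline{\cS_{-\mu}M}\gamma')_{Z^t}$, where $c'-c$ collects the bubbles over $\infty$. These have positive degree. Comparison with \eqref{eq:unitary} proves \eqref{eq:leading}. We may truncate $\gamma$ at a high power of $q$.

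By \eqref{eq:leading}, all exponents of $q$ in $(\cS_\lambda M\gamma)|_\Sigma$ are at least $(\lambda-\mu)(L_\Sigma)$. Suppose $\lambda\ne\mu$. The coefficient of a nonpositive power of $q$ in $\cS_\lambda M\gamma$ lies in $H_T^*(Z^{t_\lambda})((z^{-1}))$ and vanishes on each $\Sigma$ with $(\lambda-\mu)(L_\Sigma)>0$. Twisting $L$ by a small rational character does not change $Y$, and lets us replace this open half-space by a closed one. By \cite{TW}, a class that vanishes on all fixed components with weight in a closed half-space through the origin is killed by the Kirwan map. Therefore $\sF^Y_0(\gamma)$ equals $e^{2\pi\ii\mu(\varrho)}\kappa_T(c)$ plus positive powers of $q$. The series $I^Y$ involves only integral powers of $q$, so we may discard the fractional powers in $\gamma$. Finally, the classes $\kappa_T(c)$ span $H_Y$.
\end{proof}

\subsection{Proof of part (1) of the main theorem}
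The product $A_m(\rho)A_{-m}(-\rho)$ equals $(-1)^{\lfloor m\rfloor}(\rho+mz)$, divided by $\rho$ if $m\in\ZZ$. Since $\age_{t_\lambda}(-\rho)$ is the fractional part of $\lambda(\rho)$, this gives
\[
\omega_{t_\lambda}\prod_\rho A_{\lambda(\rho)}(\rho)=e^{2\pi\ii\lambda(\varrho)}\sh_\lambda(\omega_1).
\]
The derivative $z\partial_\gamma J^Z$ is $H^*_T(pt)$-linear in $\gamma$. So Proposition \ref{prop:abel} and \eqref{eq:shift} yield
\begin{equation}\label{eq:FF}
\varpi\,\sF^X_\tau(\gamma)=\sF^Y_\tau(\omega_1\gamma)\qquad\text{for }\tau,\gamma\in H^*_G(Z).
\end{equation}
By Proposition \ref{prop:mirror} we may write $I^X=S^X_{u_X}(p_X)$ and $I^Y=S^Y_{u_Y}(p_Y)$. For either quotient,
\begin{equation}\label{eq:Fder}
\sF_\tau(\gamma)=S_u(z\partial_\gamma p+\partial_\gamma u\star p).
\end{equation}
The map $\tau\mapsto I^Y$ intertwines $w_*$ with $\hat w$. Hence $u_Y\in H_Y^+$ when $\tau\in H_G^*(Z)$.

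Let $b_i$ be a basis of $H_X$. Apply Proposition \ref{prop:onto} to $\varpi b_i$ and antisymmetrize. By Lemma \ref{lem:varpi} and \eqref{eq:FF}, we obtain $\gamma_i\in H_G^*(Z)[z,q^{\pm1}]$ with $\sF^X_0(\gamma_i)=b_i+O(q)$. The vectors $(S^X_{u_X})^{-1}\sF^X_\tau(\gamma_i)$ then form a basis over $\Bbbk[z]((q))[[\tau]]$. By \eqref{eq:FF} and \eqref{eq:Fder}, the operator $(S^Y_{u_Y})^{-1}\varpi S^X_{u_X}$ has no negative powers of $z$. It is also $\varpi+O(1/z)$, so it equals $\varpi$. Applying this to $1$ shows that $u_X=\varphi(u_Y)$. Thus \eqref{eq:main} holds after the substitution $\sigma=u_Y(\tau)$, for even $\tau\in H^*_G(Z)$.

Now apply Proposition \ref{prop:onto} to invariant classes, symmetrize, and use \eqref{eq:Fder}. We find that the differential of $u_Y:H^*_G(Z)\to H_Y^+$ at $0$ is surjective over $\Bbbk((q))$. After translation by $u_Y(0)\in qH_Y^+[[q]]$, the map $u_Y$ therefore has a formal section over $\Bbbk((q))$. So the substitution is injective on $\Bbbk[[q,\sigma]]$, and \eqref{eq:main} follows. \qed

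\section{Split a cohomological field theory into blocks}\label{sec:blocks}
In this section the ground field is algebraically closed of characteristic zero. For semisimple theories the results follow from Teleman's classification \cite{Tel}. The decomposition in genus zero is also known; see for instance \cite{HYZZ}.

\subsection{Givental's operations}
Let $\Omega$ be a CohFT on a super vector space $V$ with pairing $\eta$. To insert $a\in V[[z]]$ at a marking means to insert $a(-\psi)$. A \emph{vacuum} is an even vector $v\in V[[z]]$ such that $\Omega_{g,n+1}(-,v)=\pi^*\Omega_{g,n}$ on $V^{\otimes n}$ and $\Omega_{0,3}(a,b,v)=\eta(a,b)$. All our CohFTs have a vacuum. A constant vacuum is a flat unit. The degree zero part of $\Omega$ makes $V$ a Frobenius algebra with unit $v(0)$.

Let $R:V'[[z]]\to V[[z]]$ be an even isometry for the pairings $(a(-z),b(z))$. Then $R^*\Omega$ is the CohFT on $V'$ given by the sum over stable graphs with $\Omega$ at the vertices, $R$ at the legs, and
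\begin{equation}\label{eq:edge}
\frac{\eta^{-1}-\bigl(R(-\psi)\otimes R(-\psi')\bigr)\eta'^{-1}}{\psi+\psi'}
\end{equation}
at the edges. Its vacuum is $R^{-1}v$. For $v'$ in the formal neighborhood of $v$, the translation
\begin{equation}\label{eq:translate}
\Omega^{v'}_{g,n}=\sum_m\frac1{m!}\pi_*\Omega_{g,n+m}\bigl(-,z(v'-v),\dots,z(v'-v)\bigr)
\end{equation}
is a CohFT with vacuum $v'$. We call this a \emph{change of vacuum}. Both operations are compatible with composition, and $R^*(\Omega^{v'})=(R^*\Omega)^{R^{-1}v'}$. See \cite[Sec~2]{PPZ} and \cite{Tel}. The assumption $v'(0)=v(0)$ made there serves only to make \eqref{eq:translate} a finite sum.

\subsection{The splitting}
\begin{proposition}\label{prop:split}
Suppose the Frobenius algebra is a product $V_1\times V_2$. There is an isometry $R\equiv1\bmod z$ such that $R^*\Omega$ is a direct sum of CohFTs on $V_1$ and $V_2$. The submodules $R(V_i[[z]])$ do not depend on the choice of $R$.
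\end{proposition}
\begin{proof}
Let $e_i$ be the unit of $V_i$. Call a list of elements of $V_1\cup V_2$ \emph{mixed} if it meets both spaces. We want $R^*\Omega$ to vanish on mixed lists. Changes of vacuum with $v'(0)=v(0)$ preserve this property in each genus, so at each step we may assume the unit is flat.

\emph{Step 1: genus zero.} Consider the connection $\nabla=d+z^{-1}\star$ on the formal Frobenius manifold of $\Omega$. The splitting of the algebra extends over this manifold, and $\ad(e_1\star)$ is invertible on off-diagonal endomorphisms. Solving order by order in $z$, we find a unique projector $\Pi$ that lifts the first projection and commutes with $\nabla_{e_1}$. By uniqueness it is self-adjoint. For constant $\xi$, the endomorphism $[\nabla_\xi,\Pi]$ is off-diagonal and commutes with $\nabla_{e_1}$, so it vanishes.

Thus $\Pi$ is flat, and its value $\Pi_0$ at the origin preserves every tangent space to the Lagrangian cone of $\Omega$. Choose an isometry $R\equiv1$ that takes $V_1[[z]]$ to the image of $\Pi_0$. The cone of $R^*\Omega$ is the image of the cone of $\Omega$ under $R^{-1}$ \cite{Giv2,FSZ}. Its tangent spaces are direct sums, so all mixed genus-zero integrals of $R^*\Omega$ vanish. The strata span $H_*(\Mb_{0,n})$, so the mixed genus-zero classes vanish as well. Replace $\Omega$ by $R^*\Omega$.

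\emph{Step 2: higher genus.} Fix $g\ge1$ and $a_1,\dots,a_n\in V_1\cup V_2$ with $a_1\in V_1$ and $a_2\in V_2$. We prove that
\[
y_m=\Omega_{g,n+m}(a_1,\dots,a_n,e_2,\dots,e_2)
\]
vanishes for all $m\ge0$, by induction on $g$ and then on $n$.

Let $\sH_m$ be Hassett's space \cite{Has} in which the first $n$ markings have weight $2/3$ and the other $m$ have very small weight. The reduction $\Mb_{g,n+m}\to\sH_m$ is a sequence of blow-downs. Each one forgets the moduli of a rational tail that carries at most one of the first $n$ markings. By Step 1, the class attached to such a tail has degree zero, because $e_2$ is a flat unit for the second summand in genus zero. By the blow-up formula, $y_m$ descends to $\sH_m$.

On $\sH_{m+k}$, let $D_{ij}$ be the divisor where the $i$-th marking meets the $j$-th of the last $k$ markings. The class $y_{m+k}$ vanishes on each $D_{1j}$, and it restricts to $y_m$ on $\bigcap_jD_{2j}\cong\sH_m$. So for $\gamma\in H^*(\sH_m)$,
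\[
\int_{\sH_m}\gamma\,y_m=\int_{\sH_{m+k}}\gamma\,y_{m+k}\prod_{j=1}^k(D_{2j}-D_{1j}).
\]
We now use a form of the nilpotence phenomenon of \cite{Voe}. Over $\mathcal M_{g,n}$, the space $\sH_{m+k}$ is a fiber power of the universal curve, and each class $D_{2j}-D_{1j}$ vanishes on the fibers. The Leray filtration is multiplicative, so for large $k$ the product vanishes over $\mathcal M_{g,n}$. By \cite[8.2.8]{Del} it is pushed forward from the normalized boundary divisors.

The class $y_{m+k}$ vanishes on these divisors. If the node is nonseparating, or both sides have positive genus, this follows from the induction on $g$. Otherwise a rational tail carries at least two of the $a_i$. Then either the tail is mixed, or the induction on $n$ applies to the other side. Hence $y_m=0$.

\emph{Step 3: uniqueness.} Suppose that $\Omega$ and $Q^*\Omega$ are both direct sums, where $Q=1+rz^m+\cdots$. For $a\in V_1$ and $b\in V_2$, the part of $(Q^*\Omega)_{0,m+3}(b,a,e_1,\dots,e_1)$ of degree $2m$ is $(-\psi_1)^m\eta(rb,a)$. So $rV_2\subset V_2$, and likewise $rV_1\subset V_1$. Replace $Q$ by $Q\exp(-rz^m)$ and repeat. We conclude that $Q$ is block diagonal.
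\end{proof}

\subsection{Theories and their blocks}
\begin{lemma}\label{lem:vacuum}
The series \eqref{eq:translate} is the expansion of a regular function of finitely many coefficients of $v'$, defined wherever $v'(0)$ is invertible.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:split} we may assume the algebra is local. Write $v'=cv''$, with $c$ a scalar and $v''(0)-v(0)$ nilpotent. The dilaton equation gives $\Omega^{v'}_{g,n}=c^{2-2g-n}\Omega^{v''}_{g,n}$. It remains to show that \eqref{eq:translate} terminates for $v''$, uniformly in $v''$.

By dimension, only the part of $\Omega_{g,n+m}$ of degree at most $j=6g-6+2n$ contributes, and all but at most $j$ of the new inputs equal $v''(0)-v(0)$. Recall that $H_i(\Mb_{g',n'})$ is spanned by classes from the normalized boundary when $i<n'-3$ \cite[Sec~2]{AC}. By iteration, $H_{\le j}(\Mb_{g,n+m})$ is spanned by product classes on strata whose valences satisfy $\sum\max(n_{\mathsf v}-3,0)\le j$. In the graph of such a stratum, the vertices that are not trivalent of genus zero have bounded total valence. So for large $m$, some connected subgraph of trivalent genus-zero vertices carries many nilpotent inputs. Its contribution depends only on the product of its inputs, which is zero.
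\end{proof}

The identities above therefore extend to all $v'$ with $v'(0)$ invertible. Clearing denominators shows that the regular function agrees with \eqref{eq:translate} whenever that series converges $\fm$-adically.

\begin{definition}
A \emph{theory} on $V[[z]]$ is a CohFT on $V$ up to change of vacuum. An \emph{isomorphism} from $\Omega'$ to $\Omega$ is an isometry $R$ such that $R^*\Omega$ and $\Omega'$ define the same theory. Write $V$ as a product of local algebras $V_b$, and choose $R\equiv1\bmod z$ with $R^*\Omega=\bigoplus_b\Omega_b$. The \emph{blocks} of $\Omega$ are the submodules $R(V_b[[z]])$, with the theories $\Omega_b$ transported by $R$.
\end{definition}

By the uniqueness in Proposition \ref{prop:split}, blocks are compatible with isomorphisms, with direct sums, and with automorphisms and extensions of the ground field.

\section{Relate the blocks}\label{sec:higher}
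\subsection{Localization}
Let $U$ be a smooth Deligne-Mumford quotient stack with a $\CC^*$-action. Assume that its coarse space is projective over an affine variety that the action contracts to a point. Let $\nu$ be the equivariant parameter and let $\Bbbk'$ be an algebraic closure of $\Bbbk(\nu)$. We work over $\Bbbk'$ and expand $S^U_u$ at $z=0$.

Let $F$ be a fixed component. On a sector of $F$, write a Chern root of its normal bundle as $\delta=w+x$, with weight $w\in\QQ^\times\nu$, and let $f$ be its age. Choose compatible rational powers of each $w$, and put
\begin{equation}\label{eq:Gamma}
\Gamma_F=\prod_\delta\delta^{\frac12-f}\exp\Bigl(\frac{\delta\log(\delta/w)-x}z+\sum_{m\ge2}\frac{B_m(f)}{m(m-1)}\Bigl(\frac z\delta\Bigr)^{m-1}\Bigr),
\end{equation}
where the $B_m$ are the Bernoulli polynomials. We give $F$ the Novikov weights $q^\beta\prod_\delta w^{-\beta(x)}$.

The next statement combines Givental's localization formula \cite{Giv1}, in the form used for non-isolated fixed loci in \cite{CGT}, with Tseng's quantum Riemann-Roch theorem \cite{Tse}. We include the argument in the generality we need.

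\begin{proposition}\label{prop:loc}
Let $u\equiv0\bmod\fm$ be an even class on $U$. For each $F$ there are a unique class $u_F$ and a unique surjection $R_F:H_U[[z]]\to H_F[[z]]$ such that
\begin{equation}\label{eq:birkhoff}
\Gamma_F^{-1}\,(S^U_ua)|_F=S^F_{u_F}(R_Fa)
\end{equation}
and $u_F$ is congruent modulo $\fm$ to an untwisted class of degree greater than two. The map $R=\bigoplus_FR_F$ is an isomorphism from the theory $\Omega^U_u$ to the theory $\bigoplus_F\Omega^F_{u_F}$.
\end{proposition}
\begin{proof}
If $u_F$ and $u'_F$ both satisfy \eqref{eq:birkhoff}, then $(S^F_{u'_F})^{-1}S^F_{u_F}=1+O(1/z)$ preserves $H_F[[z]]$. So it is the identity, which proves uniqueness. For existence we take $u$ general and specialize afterwards.

A cover of $\CC^*$ acts on the source of a fixed stable map. A component on which it acts nontrivially is rational with at most two special points, so $st$ contracts it. Among the connected components of the union of the remaining components, call those not contracted by $st$ \emph{vertices}. They map to the fixed locus. The rest of the curve consists of genus-zero tails, legs (each with one of the $n$ markings) and edges. These meet the vertices at nodes whose smoothing parameters have nonzero weight, so the decomposition is locally constant on the fixed locus.

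Virtual localization therefore writes $\Omega^U_u$ as a sum over stable graphs. A vertex contributes descendant classes of $F$, twisted by the inverse Euler class of the normal bundle. It carries any number of insertions of a series $\bt(\psi)$, the sum of $u|_F$ and all tails. A leg with input $a$ inserts $\partial_a\bt$, and every edge inserts the same bivector. Apply the same decomposition to $J^U(u)|_F$. The loci whose output marking lies on a moving component contribute the tails evaluated at $\psi=-z$, and the other loci contribute a genus-zero vertex. So $J^U(u)|_F$ is the point of the twisted cone with input $\bt$.

We next remove the twist. By Riemann-Roch, the scalar part of the twisting class rescales the Novikov weights, the insertions and the vacuum. For the remaining part, Tseng's Grothendieck-Riemann-Roch formula writes a twisted vertex as a graph sum of untwisted ones. This formula is an identity of classes on the moduli stack, so we may push it to $\Mb_{g,n}$. Absorb the vertices contracted by $st$ into the tails, legs and edges. We get a graph sum of the same shape, with untwisted vertices and a new series $\bt$. The genus-zero part of Tseng's theorem says that $\Gamma_F^{-1}J^U(u)|_F$ is the point of the untwisted cone with input $\bt$. Modulo $\fm$ and the scalar rescaling, $\bt$ is untwisted of total degree greater than two. So all sums converge, by the dimension axiom.

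The tangent space at this point is $S^F_{u_F}H_F[[z]]$ for some $u_F$ as in the statement \cite{Giv2}. Differentiating in $u$ gives \eqref{eq:birkhoff}, where $R_Fa$ is the part of $(S^F_{u_F})^{-1}\partial_a\bt(-z)$ with nonnegative powers of $z$. The map $R$ is invertible because it is so modulo $\fm$. The ancestor-descendant relation \cite{KM} turns the vertex contributions into $\Omega^F_{u_F}$ with vacuum $R_F1$, and it turns the legs into $R$.

Let $\mathsf E(\psi,\psi')$ be the resulting edge term. Restricting the graph sum to a boundary divisor inserts $\eta^{-1}-(\psi+\psi')\mathsf E$ at the node. The gluing axiom for $\Omega^U_u$ says that inserting $(R\otimes R)\eta_U^{-1}$ has the same effect. These two bivectors are equal. Otherwise the term of lowest degree in their difference would be detected on $\Mb_{0,n}\times\Mb_{0,n'}$ for large $n$ and $n'$, by nondegeneracy of the Frobenius pairing. So $R$ is an isometry and $\mathsf E$ is \eqref{eq:edge}.
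\end{proof}

\subsection{An auxiliary quotient}
Let $\g$ be the Lie algebra of $G$. Give $\bar Z=Z\times\PP(\g\oplus\CC)$ the linearization $L\boxtimes\OO(m)$, and let $\CC^*$ scale $\g$.

\begin{lemma}\label{lem:aux}
For large $m$, the second coordinate of a $T$-semistable point of $\bar Z$ is $T$-semistable, and $\bar Z^{ss}(T)=\bar Z^s(T)$.
\end{lemma}
\begin{proof}
The first claim holds because only finitely many weight polytopes occur. For the second, it suffices to show that a point $(x,[v])$ fixed by a nontrivial cocharacter $\lambda$ is unstable. We may take $\lambda$ from a finite set independent of $m$. If the point is semistable and $m$ is large, then $\lambda$ has weight zero on both $L_x$ and $v$.

The component of $Z^\lambda$ through $x$ has no $T$-semistable points, so its weight polytope misses the origin. This polytope is stable under the Weyl group of the centralizer $G_\lambda$. Its point closest to the origin therefore gives a central cocharacter of $G_\lambda$ that destabilizes $x$. This cocharacter fixes $v\in\Lie(G_\lambda)\oplus\CC$, so it destabilizes $(x,[v])$.
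\end{proof}

Fix such an $m$. Let $X'$ and $Y'$ be the quotients of $Z\times\g\subset\bar Z$ by $G$ and $T$. By the lemma and the Hilbert-Mumford criterion, $\OO(1)$ is nef on both quotients of $\bar Z$, and $X'$ and $Y'$ are proper over the affine quotients of $\g$. A connected curve of $\OO(1)$-degree zero that meets $X'$ or $Y'$ lies inside it.

Apply part (1) of the theorem to the Borel approximations $\bar Z\times_{\CC^*}(\CC^{k+1}\setminus0)\to\PP^k$. Since $\chi$ is arbitrary, we may discard the classes having positive degree on $\OO(1)$ or on $\PP^k$. Letting $k\to\infty$ gives the $\CC^*$-equivariant identity
\begin{equation}\label{eq:prime}
S^{Y'}_\sigma\circ\varpi'=\varpi'\circ S^{X'}_{\varphi'(\sigma)} .
\end{equation}
From now on $\sigma$ is a general combination of finitely many invariant even equivariant classes on $\bar Z\sslash T$ that span the even part of $H^+_{Y'}$ over $\Bbbk(\nu)$. Then $\varphi'(\sigma)$ is defined over the normal domain $\Lambda=\Bbbk[\nu][[q,\sigma]]$. The CohFTs $\Omega^{Y'}_\sigma$ and $\Omega^{X'}_{\varphi'(\sigma)}$ are defined over $\Frac\Lambda$. Indeed, all their moduli stacks are proper over one fixed vector space with positive weights, which bounds the order of the poles in $\nu$. Put $\Lambda'=\Bbbk'[[q,\sigma]]$.

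For a rational cocharacter $\zeta$, let $G_\zeta$ be its centralizer, with Weyl group $W_\zeta$. Let $\g_\zeta$ be the sum of the root spaces with $\zeta(\rho)=1$, and put $Z_\zeta=Z^\zeta\times\PP(\g_\zeta\oplus\CC)$. The semistable points of $Z_\zeta$ lie in $Z^\zeta\times\g_\zeta$. Up to a finite cover, the identity component of the stabilizer in $G\times\CC^*$ of a point over the fixed locus of $X'$ is the graph of a rational cocharacter. The same holds for $T$. So the fixed loci are
\[
(Y')^{\CC^*}=\bigsqcup_\zeta Y_\zeta,\qquad(X')^{\CC^*}=\bigsqcup_{\zeta\text{ dominant}}X_\zeta,
\]
where $Y_\zeta=Z_\zeta\sslash T$ and $X_\zeta=Z_\zeta\sslash G_\zeta$. For $\zeta=0$ we recover $X$ and $Y$, with their original Novikov weights. If $\zeta\ne0$ and $Y_\zeta\ne\emptyset$, then $\g_\zeta\ne0$, and so $G_\zeta\ne G$.

Proposition \ref{prop:loc} splits the two theories into summands indexed by $\zeta$. Denote the resulting parameters by $u^X_\zeta$ and $u^Y_\zeta$, and the projections by $R^X_\zeta$ and $R^Y_\zeta$. The group $W$ permutes the summands for $Y'$.

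\begin{lemma}\label{lem:compatible}
Let $\zeta$ be dominant. For a suitable choice of powers in \eqref{eq:Gamma}, the Novikov weights of $X_\zeta$ and $Y_\zeta$ are related as in Section \ref{sec:statement} for $G_\zeta$. The class $u^Y_\zeta$ is $W_\zeta$-invariant, and
\[
u^X_\zeta=\varphi_\zeta(u^Y_\zeta),\qquad\varpi_\zeta R^X_\zeta=|W/W_\zeta|^{1/2}R^Y_\zeta\,\varpi' .
\]
\end{lemma}
\begin{proof}
The normal bundle of $X_\zeta$ comes from the $G_\zeta$-equivariant virtual bundle $N_{Z_\zeta/\bar Z}-\g/\Lie(G_\zeta)$. The normal bundle of $Y_\zeta$ has in addition the line bundles $\pm\rho$, for the positive roots $\rho$ outside $G_\zeta$. The weights $w$ of these positive roots all have the same sign. For weights of that sign, choose $(-w)^s=e^{-\pi\ii s}w^s$.

The pair $\pm\rho$ then multiplies the Novikov weight by $e^{-\pi\ii\tilde\beta(\rho)}$. Together these factors replace $\varrho$ by the half-sum for $G_\zeta$. In \eqref{eq:Gamma} the exponentials for $\rho$ and $-\rho$ cancel, because $B_m(1-f)=(-1)^mB_m(f)$ and $B_m(1)=B_m(0)$ for $m\ge2$. What remains is $-\ii e^{\pi\ii\age_t(-\rho)}$, times $\rho$ if $\rho(t)=1$. This is the factor of $\rho$ in \eqref{eq:omega}. Hence
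\[
\Gamma_{Y_\zeta}^{-1}(\varpi'b)|_{Y_\zeta}=|W/W_\zeta|^{-1/2}\,\varpi_\zeta\bigl(\Gamma_{X_\zeta}^{-1}b|_{X_\zeta}\bigr).
\]
By uniqueness in Proposition \ref{prop:loc}, $u^Y_\zeta$ is $W_\zeta$-invariant and $R^Y_\zeta$ is $W_\zeta$-equivariant. Combining the last display with \eqref{eq:birkhoff} and \eqref{eq:prime} gives
\[
\varpi_\zeta S^{X_\zeta}_{u^X_\zeta}R^X_\zeta=|W/W_\zeta|^{1/2}S^{Y_\zeta}_{u^Y_\zeta}R^Y_\zeta\,\varpi' .
\]
Now apply \eqref{eq:main} for $(Z_\zeta,G_\zeta)$ and use uniqueness again.
\end{proof}

\subsection{Galois conjugation}
The following lemma will let us move a block out of the summand $\zeta=0$.

\begin{lemma}\label{lem:galois}
Suppose $G\ne T$. No nonzero direct factor of the quantum cohomology algebra of $X'$ at $\varphi'(\sigma)$ is both defined over $\Frac\Lambda$ and contained in the summand $\zeta=0$.
\end{lemma}
\begin{proof}
Let $d_1,\dots,d_r$ be the degrees of the basic invariants of $\g$, and let $n_+>0$ be the number of positive roots. Then $\sum d_i=\dim\g-n_+$.

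Form the $X'$-bundle over $\PP^1$ in which $\g$ is replaced by $\g\otimes\OO(1)$. Let the rotation of $\PP^1$ act trivially on the fiber over $\infty$. Consider twisted stable sections with one marking over $\infty$ and any number of further markings. Weight them by $q^\beta$, where $\beta$ is the class of the induced map to $[Z/G]$, and insert the equivariant class $\varphi'(\sigma)$ at the further markings. The $L$-degrees that occur are bounded below.

The moduli stacks are proper over $\bigoplus_iH^0(\PP^1,\OO(d_i))$. This space is the sum of its fiber at $\infty$ and the subspace of sections vanishing at $\infty$. Take the Gysin restriction to the origin of the second summand. Evaluation at $\infty$ is then proper, and pushing forward gives a class $s(z)$ on the inertia stack of $X'$. It is defined without localization, so $s=s(0)$ is integral over $\Lambda[q^{-1}]$ as an element of quantum cohomology.

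We compute $s(z)$ by localization, as in \cite[Sec~3]{Iri1}. The bubbles over $\infty$ contribute $(S^{X'})^{-1}$. So $(S^{X'}s(z))|_X$ is a sum over constant sections in $X$ with bubbles over $0$. It has no negative powers of $q$. Modulo $\fm$ it equals
\[
\frac{\prod_i\prod_{j=1}^{d_i}(d_i\nu+jz)}{\prod_\delta(\delta+z)},
\]
where $\delta$ runs over the Chern roots of the normal bundle $\g$ of $X$, all of weight $\nu$. By \eqref{eq:birkhoff}, multiplication by $s$ on the summand $\zeta=0$ is therefore defined over $\Lambda'$. Modulo $\fm$, its only eigenvalue is $c\nu^{-n_+}$, where $c=\prod d_i^{d_i}$.

Suppose a factor as in the statement exists, of dimension $k>0$. The trace of $s$ on it lies in $\Frac\Lambda$ and is integral over both $\Lambda[q^{-1}]$ and $\Lambda'$. These rings are normal, so the trace lies in $\Lambda[q^{-1}]\cap\Lambda'=\Lambda$. But it is congruent to $kc\nu^{-n_+}$ modulo $\fm$, and this is not a polynomial in $\nu$.
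\end{proof}

\subsection{Proof of part (2) of the main theorem}
Call a block of $\Omega^X_{\varphi(\sigma)}$ \emph{good} if $\Psi$ maps some block of $\Omega^Y_\sigma$ with trivial stabilizer in $W$ onto it by an isomorphism of theories. Distinct free orbits have nonzero and linearly independent images under $\Psi$. So it suffices to show that every block is good. We argue by induction on $\dim G$, for all $Z$, $\Bbbk$ and $\chi$ at once. The case $G=T$ is trivial.

Define good blocks of $X'$ in the same way, using the map $\Psi'$. Let $\zeta$ be dominant and let $b$ lie in the summand $\zeta$ for $Y'$. By Lemma \ref{lem:compatible}, $\Psi'b$ lies in the summand $\zeta$ for $X'$, and
\[
R^X_\zeta\Psi'b=\Psi_\zeta R^Y_\zeta b .
\]
Every block of $Y'$ has a $W$-translate in a dominant summand $\zeta$, and the stabilizer of that translate lies in $W_\zeta$. By Proposition \ref{prop:loc}, a block of $X'$ is thus good if and only if the corresponding block of $X_\zeta$ is good at the parameter $u^Y_\zeta$.

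We check that this parameter is general. Differentiating \eqref{eq:birkhoff} gives $R^Y_\zeta\xi=du^Y_\zeta(\xi)\star R^Y_\zeta1$ at $z=0$. Hence the differential of $\sigma\mapsto u^Y_\zeta$ maps onto the even part of $H^+_{Y_\zeta}$, even modulo $\fm$. The constant term of $u^Y_\zeta$ is untwisted of degree greater than two. By the dimension axiom, all our series are coefficientwise polynomial in the coordinates of such classes. On the ring of series with this property, substitution of $u^Y_\zeta$ is defined and injective. So goodness at $u^Y_\zeta$ is equivalent to goodness at the general point.

By induction, all blocks of $X'$ in the summands $\zeta\neq0$ are good. The two CohFTs, the $W$-action and $\Psi'$ are defined over $\Frac\Lambda$. So the Galois group of this field permutes the blocks of $X'$ and preserves goodness. Modulo $z$, the sum of the blocks in a Galois orbit is a direct factor of quantum cohomology defined over $\Frac\Lambda$. By Lemma \ref{lem:galois}, every orbit meets a summand with $\zeta\ne0$. Hence all blocks of $X'$ are good. Taking $\zeta=0$ shows that all blocks of $X$ are good. \qed

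\section{Extensions and applications}\label{sec:apps}
We use the following consequence of \cite{Rei}. Suppose stability equals semistability. Then an equivariant blow-up with center in the unstable locus has an ample linearization with the same semistable locus, which agrees there with a power of the original one.

\subsection{Affine and singular varieties}
\begin{corollary}\label{cor:affine}
Let $Z$ be a polarized projective $G$-variety, or an affine $G$-variety linearized by a character $\theta$. Suppose that $Z^{ss}(T)=Z^s(T)$ is smooth and nonempty and that $Z\sslash T$ is proper. Then Theorem \ref{thm:main} holds for $Z\sslash G$ and $Z\sslash T$, with $\chi=1$.
\end{corollary}
\begin{proof}
In the affine case, embed $Z$ in a representation $V$. Take its closure in $\PP(V\oplus\CC)$, with the linearization $\OO(m)\otimes\theta$ for large $m$. Homogenizing semi-invariants shows that $T$-stable points remain stable. The old quotient is proper and dense in the new one, so no new semistable points appear. This reduces us to the projective case. There the singular locus is $G$-invariant and $T$-unstable, so a $G$-equivariant resolution leaves $Z^s(T)$ unchanged. Both steps also preserve $Z^s(G)=\bigcap_{g\in G}gZ^s(T)$.
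\end{proof}

\subsection{Reduction to abelian stabilizers}
By a \emph{projective orbifold} we mean a smooth proper connected Deligne-Mumford quotient stack with projective coarse space.

\begin{corollary}\label{cor:all}
Every projective orbifold $X$ has a presentation $Z\sslash G$ as in Section \ref{sec:statement}. Hence Theorem \ref{thm:main} computes its Gromov-Witten classes in all genera from those of an orbifold with abelian stabilizers.
\end{corollary}
\begin{proof}
By \cite[Sec~5]{Kre} we can write $X=[U/G]$, with $G$ a general linear group and $U$ locally closed in the stable locus of a projective space. Since $X$ is proper, $U$ is the whole semistable locus of its closure. After equivariant blow-ups we obtain a smooth projective $Z$ with $Z^{ss}(G)=U$, whose complement is a union of smooth invariant divisors $D_i$.

Let $F$ be a fixed component of a nontrivial cocharacter $\lambda$. It misses $U$, so it lies in some $D_i$. The line bundle $\OO(D_i)|_F$ is a quotient of $N_{F/Z}$, so $\lambda$ acts on it nontrivially. Thus $\lambda$ has nonzero weight on $(L+\sum\epsilon_iD_i)|_F$ for general small rational $\epsilon_i$. Finitely many pairs $(\lambda,F)$ account for all points with infinite $T$-stabilizer. For the perturbed linearization these points are all unstable, so $Z^{ss}(T)=Z^s(T)$. The perturbation does not change $X$.
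\end{proof}

\subsection{Example: binary cubics}
Let $G=GL_2$ act on $\mathrm{Sym}^3\CC^2\otimes\det^{-1}$, with $\theta=\det$. The stable locus is the orbit of cubics with distinct roots, so $X=BS_3$. The weights of $T$ are $(2,-1)$, $(1,0)$, $(0,1)$ and $(-1,2)$. Thus $Y$ is a toric surface with two orbifold points of order two and one of order three, and $\dim H_Y=8$. The space $H_Y^-$ has dimension three, with one basis vector for each conjugacy class of $S_3$.

The Chen-Ruan product with $\varpi(1)$ kills the twisted sectors. So the surjectivity of $H_Y^+\to H_Y^-$ on which the construction of \cite{CKS} rests fails at $q=0$. Theorem \ref{thm:main} nevertheless applies. It shows that $Y$ has exactly three free orbits of blocks, one for each irreducible representation of $S_3$. Their Gromov-Witten classes compute the classes of admissible $S_3$-covers in every genus.

\end{document}
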